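# Norm forms as products of linear polynomials, without the inverse theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Browning and Matthiesen proved that the Brauer–Manin obstruction controls the Hasse principle and weak approximation for the equation $\mathrm{Nm}_K(x)=P(t)$, where $K$ is any number field and $P$ splits over $\mathbb Q$. Their proof uses the inverse theorem for the Gowers norms, equidistribution on nilmanifolds and a pseudorandom majorant. We give a short proof that uses none of these. The new ingredient is an elementary inequality: Dirichlet convolution with a short sequence raises the order of Gowers uniformity by one, with polynomial bounds.

## 1. Introduction

For a number field $K$, write $\mathrm{Nm}_K$ for the norm to $\mathbb Q$, viewed as a form in $[K:\mathbb Q]$ variables. We reprove the following theorems of Browning and Matthiesen [BM, Theorems 1.1 and 1.3].

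**Theorem A.** *Let $K$ be a number field, and let $P\in\mathbb Q[t]$ be a non-constant polynomial all of whose roots are rational. The Brauer–Manin obstruction is the only obstruction to the Hasse principle and weak approximation on any smooth projective model of the variety $\mathrm{Nm}_K(x)=P(t)$.*

**Theorem B.** *Let $K_1,\dots,K_r$ be number fields, and let $f_1,\dots,f_r\in\mathbb Q[u_1,\dots,u_s]$ be non-zero, pairwise non-proportional linear forms. The variety*
$$\mathcal V:\qquad f_i(u)=\mathrm{Nm}_{K_i}(x_i)\neq0\qquad(1\le i\le r)$$
*satisfies the Hasse principle and weak approximation.*

Theorem A follows from Theorem B by a known descent (§6). The difficulty lies in Theorem B.

### Previous work

When $P$ has two distinct roots, Theorem A was proved using the circle method [HBS, CHS]. For any number of roots it was proved for quadratic $K$ in [BMS]. For cyclic $K$, Harpaz, Skorobogatov and Wittenberg [HSW] gave a short deduction from the Green–Tao–Ziegler theorem on linear equations in primes. The general case is due to [BM]. Matthiesen [M] refined its analytic part, and Harpaz and Wittenberg [HW] derived a general fibration theorem from that refinement.

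As far as I know, every previous proof of the general case rests on the inverse theorem for the Gowers norms [GTZ] and on quantitative equidistribution on nilmanifolds [GT2]. The stronger inverse theorem of Leng, Sah and Sawhney [LSS] can remove the need for a majorant in problems of this kind, as in Kai's work [K]. That route still needs both theories.

### What is new

Write $[\pm X]=[-X,X]\cap\mathbb Z$. For $f:\mathbb Z^d\to\mathbb C$ put $\Delta_vf(x)=f(x+v)\overline{f(x)}$ and $\Delta_{v_1,\dots,v_k}=\Delta_{v_1}\cdots\Delta_{v_k}$. For $f:\mathbb Z\to\mathbb C$ supported in $[\pm X]$, define
$$U_1(f;X)=\frac1X\max_{P}\Big|\sum_{x\in P}f(x)\Big|,\qquad U_k(f;X)=\frac1{X^{k+1}}\sum_{h\in\mathbb Z^k}\sum_{x}\Delta_hf(x)\quad(k\ge2),$$
where $P$ runs over finite arithmetic progressions. For $k\ge2$ this is the $2^k$-th power of a normalised Gowers norm.

**Theorem C.** *For each $k\ge1$ there is a constant $C$ with the following property. Let $A,X$ be positive integers. Let $\alpha,\beta:\mathbb Z\to[-1,1]$ be supported in $\{1,\dots,A\}$ and $[\pm X]$ respectively. Suppose that*
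$$(\alpha*\beta)(y)=\sum_{ax=y}\alpha(a)\beta(x)$$
*also takes values in $[-1,1]$. Then*
$$U_{k+1}(\alpha*\beta;AX)^C\ll_k A^{-1}+A^C\,U_k(\beta;X).$$

The proof uses only Cauchy–Schwarz, Parseval and the pigeonhole principle.

Theorem C applies to our problem because a product of norms is a norm. We start with a weight supported on norms and a simple model for it. Counting lattice points shows that they agree on arithmetic progressions. We then convolve both $r$ times with sets of small norms. The weight is still supported on norms, and by Theorem C it now agrees with its model in $U_{r+1}$. This is enough to count solutions. The bounds are polynomial, so no majorant is needed.

Theorems A and B are obtained in full. The proof of Theorem B is self-contained apart from textbook facts. The only research result we quote is the descent theorem in §6, which [BM] quotes for the same purpose. We count solutions with weights of our own choosing, so we neither use nor reprove the auxiliary asymptotic formula [BM, Theorem 5.2].

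### Sources of ideas

Lemmas 1 and 2 are standard arguments from [G, GT1], and Lemma 4 is Brun's pure sieve. The case $k=1$ of Theorem C is a form of Vinogradov's bilinear estimate. Degree lowering, in which one shows that the frequencies of derivatives lie on major arcs, is due to Peluse [P] and Peluse–Prendiville [PP], who used it for polynomial progressions. See [GrT] for a recent application to linear patterns. Frantzikinakis and Host [FH] passed from progressions to all Gowers norms for bounded multiplicative functions, using the inverse theorem. Our model is of the Cramér type used in [TT, K].

### Notation

We write $e(\theta)=e^{2\pi i\theta}$ and $\widehat f(\theta)=\sum_xf(x)e(\theta x)$. The distance from $\theta$ to $\mathbb Z$ is $\|\theta\|$. The symbol $\mathbb E$ denotes an average, and $\tau(m)$ is the number of positive divisors of $m$. A function is *1-bounded* if $|f|\le1$.

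Expanding the definitions gives, for $k\ge1$,
$$\sum_{h\in\mathbb Z^k}\sum_x\Delta_hf(x)=\sum_{h\in\mathbb Z^{k-1}}\Big|\sum_x\Delta_hf(x)\Big|^2\ge0, \tag{1}$$
$$U_2(f;X)=X^{-3}\int_0^1|\widehat f|^4,\qquad U_{k+1}(f;X)=X^{1-k}\sum_{h\in\mathbb Z^{k-1}}U_2(\Delta_hf;X). \tag{2}$$
If $f$ is 1-bounded, then $U_k(f;X)\ll_k1$. Hence the constant $C$ in Theorem C may always be increased.

## 2. Cauchy–Schwarz

**Lemma 1.** *Let $\mathcal B=[\pm N_1]\times\dots\times[\pm N_d]$, and let $H$ be a positive integer. Let $v_1,\dots,v_k\in\mathbb Z^d$ be such that the $i$-th coordinate of each $Hv_j$ is $O(N_i)$. Let $w$ be supported in $\mathcal B$, and let $g_j:\mathbb Z^d\to\mathbb C$ be 1-bounded and invariant under translation by $v_j$. Then*
$$\big|\mathbb E_{\mathcal B}\,wg_1\cdots g_k\big|^{2^k}\ll\mathbb E_{h\in[\pm H]^k}\big|\mathbb E_{\mathcal B}\,\Delta_{h_1v_1,\dots,h_kv_k}w\big|.$$

*Proof.* The case $k=0$ is trivial. For $k\ge1$ put $W=wg_1\cdots g_{k-1}$. Then
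$$\sum_xW(x)g_k(x)=\sum_xg_k(x)\,\frac1H\sum_{t=1}^HW(x+tv_k),$$
and only $O(|\mathcal B|)$ values of $x$ contribute on the right. Cauchy–Schwarz gives
$$|\mathbb E_{\mathcal B}Wg_k|^2\ll\mathbb E_{h\in[\pm H]}|\mathbb E_{\mathcal B}\Delta_{hv_k}W|.$$
Raise this to the power $2^{k-1}$ and use Hölder's inequality. Then apply the inductive hypothesis to $\Delta_{hv_k}w$ and the functions $\Delta_{hv_k}g_j$ with $j<k$. ∎

**Lemma 2.** *Fix non-zero, pairwise non-proportional linear forms $f_1,\dots,f_r$ in $s$ variables with integer coefficients. Let $F_1,\dots,F_r$ be 1-bounded and supported in $[\pm N]$. Let $\mathcal D\subset[\pm N]^s$ be a product of $s$ arithmetic progressions. Then*
$$\Big|N^{-s}\sum_{u\in\mathcal D}\prod_{i=1}^rF_i(f_i(u))\Big|^{2^{r+1}}\ll\min_iU_{r+1}(F_i;N).$$

*Proof.* For a progression $P\subset[\pm N]$, the geometric series bound gives $\|\widehat{1_P}\|_{4/3}\ll N^{1/4}$. By Parseval and Hölder, it follows that
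$$U_1(g;N)^4\ll U_2(g;N) \tag{3}$$
for every $g$ supported in $[\pm N]$.

By symmetry it is enough to prove the bound with $i=r$. For $j<r$ choose $v_j\in\mathbb Z^s$ with $f_j(v_j)=0$ and $c_j:=f_r(v_j)\ne0$. Apply Lemma 1 with $H=N$, $g_j=F_j\circ f_j$ and $w=1_{\mathcal D}\cdot(F_r\circ f_r)$.

The differenced function $w$ is $(\Delta_{c_1h_1,\dots,c_{r-1}h_{r-1}}F_r)\circ f_r$, restricted to a product of progressions. Summing first over a variable that occurs in $f_r$, we get
$$\Big|N^{-s}\sum_{u\in\mathcal D}\prod_iF_i(f_i(u))\Big|^{2^{r-1}}\ll\mathbb E_{h\in[\pm N]^{r-1}}\,U_1(\Delta_{c_1h_1,\dots,c_{r-1}h_{r-1}}F_r;N).$$
Take fourth powers, and use Hölder and (3). By positivity we may extend the sum from the tuples $(c_jh_j)$ to all of $\mathbb Z^{r-1}$. Now (2) finishes the proof. ∎

## 3. Proof of Theorem C

Let $b$ be 1-bounded and supported in $[\pm X]$. Then $|\widehat b|\le3X$, $\int_0^1|\widehat b|^2\le3X$, and the derivative of $\widehat b$ has modulus at most $4\pi X^2$. If $|\widehat b(\xi)|\ge\delta X$, then $|\widehat b|\ge\delta X/2$ within distance $\delta/(8\pi X)$ of $\xi$. Hence
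$$|\widehat b(\xi)|\ge\delta X\quad\Longrightarrow\quad\int_{\|\theta-\xi\|\le1/X}|\widehat b(\theta)|^2\,d\theta\gg\delta^3X. \tag{4}$$

The next lemma is the main step. In its proof, certain frequencies $\theta_a$ behave like $\xi/a$. Cauchy–Schwarz forces an iterated difference of $a\mapsto\theta_a$ to be nearly zero. The corresponding difference of $1/a$ is a non-zero rational number, so $\xi$ must lie on a major arc.

**Lemma 3.** *Let $m,A,X$ be positive integers, and put $N=AX$ and $Q=2^{m+2}A^{2^m}$. Let $b$ and $F$ be 1-bounded and supported in $[\pm X]$ and $[\pm N]$ respectively. Let $c_1,\dots,c_m\in[\pm mX]$, and set*
$$G_a(y)=\prod_{j=1}^mF(y+c_ja),\qquad\delta=\mathbb E_{1\le a\le A}\ \max_\theta\frac{|\widehat b(a\theta)|\,|\widehat{G_a}(\theta)|}{XN}.$$
*Then*
$$\delta^{5\cdot2^m}\ll_m\frac1A+\frac1X\int_{\mathfrak M}|\widehat b|^2,$$
*where $\mathfrak M$ is the set of $\xi\in\mathbb R/\mathbb Z$ such that $\|q\xi\|\le Q/X$ for some integer $1\le q\le Q$.*

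*Proof.* We may assume $\delta>0$.

*Step 1: a common frequency.* Each term in the average defining $\delta$ is at most $9$. So for $\gg\delta A$ values of $a$ there is a $\theta_a$ with
$$|\widehat b(a\theta_a)|\gg\delta X,\qquad|\widehat{G_a}(\theta_a)|\gg\delta N.$$
Among the points $a\theta_a\in\mathbb R/\mathbb Z$, take a maximal subset with mutual distances greater than $2/X$. By (4) and Parseval it has $O(\delta^{-3})$ elements. Hence there are a frequency $\xi$ and a set $\mathcal E$ of $\gg\delta^4A$ of these values of $a$ such that
$$|\widehat b(\xi)|\gg\delta X,\qquad\|a\theta_a-\xi\|\le2/X\quad(a\in\mathcal E). \tag{5}$$

*Step 2: removing $F$.* Put
$$w(a,y)=\epsilon_a\,e(\theta_ay)\qquad(a\in\mathcal E,\ |y|\le(m+1)N),$$
and $w=0$ elsewhere. For suitable $\epsilon_a$ of modulus one,
$$\sum_{a,y}w(a,y)\prod_{j=1}^mF(y+c_ja)=\sum_{a\in\mathcal E}|\widehat{G_a}(\theta_a)|\gg\delta^5AN.$$
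The $j$-th factor is invariant under translation by $v_j=(1,-c_j)$. Apply Lemma 1 with $H=A$ and $\mathcal B=[\pm A]\times[\pm(m+1)N]$.

For $t\in\mathbb Z^m$ and $\omega\in\{0,1\}^m$ write $a_\omega=a+\omega\cdot t$. The function $y\mapsto\Delta_{t_1v_1,\dots,t_mv_m}w(a,y)$ vanishes unless every $a_\omega$ lies in $\mathcal E$. In that case it is a constant of modulus one times $e(\pm\phi y)$, restricted to an interval of length $O(N)$, where
$$\phi=\phi(a,t)=\sum_\omega(-1)^{|\omega|}\theta_{a_\omega}.$$
Summing the geometric series gives
$$\delta^{5\cdot2^m}\ll A^{-m-1}\sum_{(a,t):\ \text{all }a_\omega\in\mathcal E}\min\Big(1,\frac1{N\|\phi\|}\Big).$$
The terms with some $t_j=0$ contribute $O(1/A)$. So do the terms with $\|\phi\|>1/X$. If there are no other terms, we are done. Otherwise fix $(a,t)$ such that all $a_\omega\in\mathcal E$, all $t_j\neq0$, and $\|\phi\|\le1/X$.

*Step 3: clearing denominators.* Define the integers
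$$\Pi=\prod_\omega a_\omega\le A^{2^m},\qquad q=\sum_\omega(-1)^{|\omega|}\frac{\Pi}{a_\omega}.$$
Then $|q|\le2^m\Pi$. Moreover $q\ne0$, because
$$\frac q\Pi=\int_0^1x^{a-1}\prod_{j=1}^m(1-x^{t_j})\,dx$$
and the integrand does not vanish on $(0,1)$.

Since $\Pi\phi=\sum_\omega(-1)^{|\omega|}(\Pi/a_\omega)\,a_\omega\theta_{a_\omega}$, (5) gives
$$\|q\xi\|\le\|\Pi\phi\|+2^{m+1}\Pi/X\le(1+2^{m+1})\Pi/X.$$
Every $\theta$ within $1/X$ of $\xi$ therefore satisfies $\|q\theta\|\le Q/X$, and so lies in $\mathfrak M$. By (4) and (5), $\delta^3\ll X^{-1}\int_{\mathfrak M}|\widehat b|^2$. Since $\delta\le9$, the lemma follows. ∎

**Proof of Theorem C.** Put $F=\alpha*\beta$, $N=AX$, $m=2^{k-1}$ and $\delta=U_{k+1}(F;N)$. Since $F$ is real,
$$N^{k+2}\delta=\sum_{y_0,y_1,y_2}\ \sum_{t\in[\pm2N]^{k-1}}\ \prod_{\omega\in\{0,1\}^{k-1}}\Phi_\omega,$$
where
$$\Phi_\omega=F(y_0+\omega\cdot t)\,F(y_1+\omega\cdot t)\,F(y_2+\omega\cdot t)\,F(y_1+y_2-y_0+\omega\cdot t).$$
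Expand the single factor $F(y_0)$ of $\Phi_0$ as a convolution, so that $y_0=ax$. The tuple $(x,y_1,y_2,t)$ ranges over the box
$$\mathcal B=[\pm X]\times[\pm N]^2\times[\pm2N]^{k-1},$$
and $A|\mathcal B|\asymp N^{k+2}$. Therefore
$$\delta\ll\mathbb E_{1\le a\le A}\Big|\mathbb E_{\mathcal B}\,w_a\prod_{\omega\ne0}\Phi_\omega\Big|,\qquad w_a=1_{\mathcal B}\cdot\beta(x)F(y_1)F(y_2)F(y_1+y_2-ax).$$

If $\omega_j=1$, then $\Phi_\omega$ is invariant under the translation
$$v_j:\ (x,y_1,y_2,t_j)\mapsto(x+1,\ y_1+a,\ y_2+a,\ t_j-a).$$
Let $g_j$ be the product of the $\Phi_\omega$ for which the first non-zero coordinate of $\omega$ is the $j$-th. Apply Lemma 1 with $H=X$. The translation $v_j$ increases each of $y_1$, $y_2$ and $y_1+y_2-ax$ by $a$. Writing $b=\Delta_h\beta$ and $G_a=\Delta_{ah}F$, we obtain
$$\delta^{m}\ll\mathbb E_{h\in[\pm X]^{k-1}}\ \mathbb E_{1\le a\le A}\ \frac1{XN^2}\Big|\sum_{x,y_1,y_2}b(x)G_a(y_1)G_a(y_2)G_a(y_1+y_2-ax)\Big|.$$
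The inner sum equals $\int_0^1\widehat b(a\theta)\widehat{G_a}(\theta)\widehat{G_a}(-\theta)^2\,d\theta$. By Parseval its modulus is at most $3N\max_\theta|\widehat b(a\theta)\widehat{G_a}(\theta)|$.

Now $G_a(y)=\prod_\omega F(y+(\omega\cdot h)a)$, so Lemma 3 applies for each fixed $h$. With Hölder's inequality it gives, for some $C'=C'(k)$,
$$\delta^{C'}\ll\frac1A+\frac1{X^k}\int_{\mathfrak M}\ \sum_{h\in\mathbb Z^{k-1}}|\widehat{\Delta_h\beta}(\xi)|^2\,d\xi.$$
The set $\mathfrak M$ has measure at most $2Q^2/X$, and $Q\ll A^{2^m}$. So it remains to prove that
$$\sum_{h\in\mathbb Z^{k-1}}|\widehat{\Delta_h\beta}(\xi)|^2\ll Q^2X^{k+1}\,U_k(\beta;X)\qquad(\xi\in\mathfrak M). \tag{6}$$

If $k\ge2$, the left side of (6) equals
$$\sum_{t\in\mathbb Z}e(\xi t)\sum_{h\in\mathbb Z^{k-1}}\sum_x\Delta_h\Delta_t\beta(x).$$
The coefficient of $e(\xi t)$ is non-negative by (1). The expression is therefore at most its value at $\xi=0$, which is $X^{k+1}U_k(\beta;X)$.

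If $k=1$, choose $q\le Q$ with $\|q\xi\|\le Q/X$. On each residue class modulo $q$ in $[\pm X]$, the function $e(\xi x)$ has total variation $O(Q/q)$. Partial summation gives $|\widehat\beta(\xi)|\ll QX\,U_1(\beta;X)$. This implies (6), since $U_1(\beta;X)\le3$. ∎

## 4. A sieve lemma

Fix an integer $L_0\ge2$. Let $\ell$ be a large integer and put
$$L=L_0^{\ell},\qquad z=L^{\ell},\qquad X=z^{\ell}.$$
Any fixed power of $L$ is eventually smaller than $z$. A positive integer up to $X$ has at most $\ell$ prime factors larger than $z$, counted with multiplicity. Also
$$\sum_{p\le z}\frac1p\ll\log\log z\ll\log\ell. \tag{7}$$
Call a quantity *negligible* if it is $O_R(L^{-R})$ for every fixed $R$. Let $\mu$ denote Haar probability measure on $\mathbb Z_p^d$.

**Lemma 4.** *Fix $d,D\ge1$. Let $T\ge X^{1/D}$, and let $\mathcal R\subset[-T,T]^d$ be a Borel set that meets each line parallel to a coordinate axis in at most $D$ intervals. Let $q\le z$ be a positive integer. For each prime $p\le z$ let $E_p\subset\mathbb Z_p^d$, and suppose that:*

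- *if $p\mid q$, then $E_p$ is a union of cosets of $q\mathbb Z_p^d$;*
- *if $p\nmid q$, then $E_p$ is a union of cosets of $p\mathbb Z_p^d$, and $\mu(E_p)\ge1-D/p$.*

*Then, for every fixed $R$,*
$$\#\{x\in\mathcal R\cap\mathbb Z^d:\ x\in E_p\text{ for all }p\le z\}=\operatorname{vol}(\mathcal R)\prod_{p\le z}\mu(E_p)+O_{d,D,L_0,R}(T^dL^{-R}).$$

*Proof.* Consider two measures on $\prod_{p\le z}\mathbb Z_p^d$. The first is the counting measure of $\mathcal R\cap\mathbb Z^d$, embedded diagonally. The second is $\operatorname{vol}(\mathcal R)$ times Haar measure. Replacing sums by integrals one coordinate at a time shows that they differ by $O(T^{d-1})$ on any residue class.

Let $\chi$ be the indicator function of $\prod_pE_p$. For a set $I$ of primes $p\le z$ not dividing $q$, let $\chi_I$ be the indicator function of the conditions
$$x\in E_p\ \ (p\mid q),\qquad x\notin E_p\ \ (p\in I).$$
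Truncated inclusion–exclusion gives, for any $J\ge1$,
$$\Big|\chi-\sum_{|I|<J}(-1)^{|I|}\chi_I\Big|\le\sum_{|I|=J}\chi_I.$$
There are at most $z^J$ sets $I$ with $|I|\le J$. Each such $\chi_I$ is periodic with modulus at most $z^{J+1}$. Integrating against both measures, we find that the error in the lemma is
$$\ll z^{(d+1)(J+1)}T^{d-1}+\frac{T^d}{J!}\Big(\sum_{p\le z}\frac Dp\Big)^J.$$
Take $J=\lfloor\ell/(4D(d+1))\rfloor$. For large $\ell$, the first term is at most $T^dX^{-1/(2D)}$. By (7), the second is at most $T^d\exp(-c\,\ell\log\ell)$ for some fixed $c>0$. Both are $T^d$ times a negligible quantity. ∎

## 5. Proof of Theorem B

### 5.1. Set-up

Let $n_i=[K_i:\mathbb Q]$ and $n=n_1\cdots n_r$. On $K_i$ we use coordinates from an integral basis whose first element is $1$. After scaling $u$, we may assume that the $f_i$ have integer coefficients.

Suppose we are given points $(u^{(v)},x_i^{(v)})\in\mathcal V(\mathbb Q_v)$ for all places $v$, and a finite set $S$ of primes. We must find a rational point close to the given points at $S\cup\{\infty\}$. Enlarge $S$ so that for every $p\notin S$:

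- $p>8n^2r^4$;
- $p$ is unramified in every $K_i$;
- the $f_i$ are non-zero and pairwise non-proportional modulo $p$.

For $\rho\in\mathbb Q^\times$, the map $(u,x_i)\mapsto(\rho^nu,\rho^{n/n_i}x_i)$ is an automorphism of $\mathcal V$. Take $\rho$ small at all places of $S\cup\{\infty\}$. We may then assume that the given points are integral at each $p\in S$, and that
$$|u^{(\infty)}|<1,\qquad 0<|f_i(u^{(\infty)})|<2^{-r}. \tag{8}$$
Here $|u|$ is the maximum norm. Let $\sigma_i$ be the sign of $f_i(u^{(\infty)})$.

Fix a positive integer $M$ whose prime factors are exactly the primes in $S$, and fix a small $\eta>0$. It suffices to find a rational point that is congruent to the given point modulo $M$ at each $p\in S$, and is within $O(\eta)$ of the given real point.

Constants in $O(\eta)$ depend only on $\mathcal V$ and the real point. Other implied constants may depend on all the fixed data, but not on $\ell$. We use the parameters $L,z,X$ of §4 with $L_0=(M+1)^n$, and take $\ell$ large.

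### 5.2. A weight on norms and its model

In this subsection we fix $i$ and drop it from the notation. Let $\mathcal O$ be the ring of integers of $K$, and put $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ and $K_{\mathbb R}=K\otimes\mathbb R$.

**The real place.** Consider the open convex cone
$$\Gamma=\{\rho y:\ \rho>0,\ y\in K_{\mathbb R},\ |y-1|<\eta\}.$$
For small $\eta$ we have $\mathrm{Nm}(y)\asymp|y|^{[K:\mathbb Q]}$ on $\Gamma$. So the region
$$\mathcal R_t=\{x\in x^{(\infty)}\Gamma:\ |\mathrm{Nm}(x)|\le t\}$$
is bounded. By homogeneity it has volume $\kappa_\infty t$, for a constant $\kappa_\infty>0$.

For any invertible $x_0\in K_{\mathbb R}$ and any integer $m\ne0$, we have
$$\#\{x\in\mathcal O\cap x_0\Gamma:\ \mathrm{Nm}(x)=m\}\le\tau(m)^n. \tag{9}$$
Indeed, the ratio of two such elements is $1+O(\eta)$. If they generate the same ideal, this ratio lies in the lattice $\mathcal O$, and so it equals $1$ when $\eta$ is small. By unique factorisation there are at most $\tau(m)^n$ ideals of norm $|m|$. This proves (9).

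**The finite places.** Put
$$\Omega_p=\begin{cases}x^{(p)}(1+M\mathcal O_p),&p\in S,\\ \mathcal O_p^\times,&p\notin S,\end{cases}\qquad V_p=\mathrm{Nm}(\Omega_p),\qquad\kappa_p=\frac{\mu(\Omega_p)}{\mu(V_p)}.$$
For $p\notin S$ we have $V_p=\mathbb Z_p^\times$, because $p$ is unramified. For these primes $\mu(\Omega_p)\ge(1-1/p)^n$, so $\kappa_p=1+O(1/p)$.

For $p\in S$ the group $\mathrm{Nm}(1+M\mathcal O_p)$ is open, since it contains the $n$-th powers of $1+M\mathbb Z_p$. So $\Omega_p$ and $V_p$ are compact and open. Fix a power $M'$ of $M$ such that they are unions of residue classes modulo $M'$, for all $p\in S$ and all $i$.

A continuous surjective homomorphism of compact groups preserves Haar probability measure. On an open group of units, additive Haar measure is also a multiplicative Haar measure. Hence the norm sends the uniform measure on $\Omega_p$ to the uniform measure on $V_p$. That is, for every residue class $I\subset\mathbb Z_p$,
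$$\mu\{x\in\Omega_p:\ \mathrm{Nm}(x)\in I\}=\kappa_p\,\mu(V_p\cap I). \tag{10}$$
Put $\kappa=\kappa_\infty\prod_{p\le z}\kappa_p$. By (7), both $\kappa$ and $1/\kappa$ are at most $\ell^{O(1)}$.

**The weights.** For integers $m$ with $0<\sigma m\le X$, define
$$\beta(m)=\#\{x\in\mathcal O\cap x^{(\infty)}\Gamma:\ \mathrm{Nm}(x)=m,\ x\in\Omega_p\text{ for all }p\le z\},$$
$$\beta'(m)=\begin{cases}\kappa,&\text{if }m\in V_p\text{ for all }p\le z,\\0,&\text{otherwise.}\end{cases}$$
Set both functions equal to zero elsewhere.

If $m$ is in the support of either function, then $v_p(m)$ is fixed for $p\in S$, and is zero for the other $p\le z$. Together with (9), this gives
$$\tau(m)\ll2^\ell\le L,\qquad\beta(m),\ \beta'(m)\ll L^n. \tag{11}$$

**Lemma 5.** *The quantity $U_1(\beta-\beta';X)$ is negligible.*

*Proof.* A progression with common difference $q>z/M'$ has $O(X/z)$ terms in $[\pm X]$, so (11) suffices for it. For $q\le z/M'$ it is enough, by subtraction, to consider
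$$P=\{m\equiv m_0\ (\mathrm{mod}\ q):\ 0<\sigma m\le t\},\qquad t\le X.$$
Put $I_p=m_0+q\mathbb Z_p$. We apply Lemma 4 twice, with modulus $qM'$.

For $\sum_P\beta$, take $d=[K:\mathbb Q]$, $T\asymp X^{1/d}$, the region $\mathcal R_t$, and $E_p=\{x\in\Omega_p:\mathrm{Nm}(x)\in I_p\}$. The region is cut out of a convex set by a polynomial inequality of bounded degree, so it meets each line in $O(1)$ intervals.

For $\kappa^{-1}\sum_P\beta'$, take $d=1$, $T=X$, the interval $0<\sigma m\le t$, and $E_p=V_p\cap I_p$.

By (10), the sums $\sum_P\beta$ and $\sum_P\beta'$ have the same main term, namely $\kappa t\prod_{p\le z}\mu(V_p\cap I_p)$. Both errors are $X$ times a negligible quantity. ∎

### 5.3. Multiplying by small norms

Let $C$ be a positive integer for which Theorem C holds for all $k\le r$. Define
$$\nu=2r+n+1,\qquad B=2^{r+1}(r\nu+3),$$
$$A_{r+1}=L^B,\qquad A_j=A_{j+1}^{2C^2}\quad(j=r,\dots,1),$$
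$$A=A_1\cdots A_r,\qquad N=AX.$$
The numbers $A_j$ and $A$ are fixed powers of $L$. The divisor bound therefore gives $\tau(a)\le L^{o(1)}$ for $1\le a\le A$.

For each $i$, fix a coordinate cube of positive volume inside the open set $\{y\in\Gamma_i:\frac12<\mathrm{Nm}(y)<1\}$. For $1\le j\le r$, dilate this cube by $A_j^{1/n_i}$. Let $\mathcal Y_{ij}$ be the set of points of $1+M\mathcal O_i$ in the dilated cube. It is a product of $n_i$ progressions with common difference $M$, each of length $\asymp A_j^{1/n_i}$. Put
$$\mathcal A_{ij}=\mathrm{Nm}(\mathcal Y_{ij})\subset(A_j/2,A_j),$$
and let $\alpha_{ij}$ be the indicator function of $\mathcal A_{ij}$. All elements of $\mathcal A_{ij}$ are congruent to $1$ modulo $M$.

Our final weight and its model are
$$F_i=\alpha_{ir}*\dots*\alpha_{i1}*\beta_i,\qquad F_i'=\alpha_{ir}*\dots*\alpha_{i1}*\beta_i'.$$
They are supported in $[\pm N]$.

**Lemma 6.** *We have $0\le F_i,F_i'\le L^\nu$ and $U_{r+1}\big(L^{-\nu}(F_i-F_i');N\big)\ll L^{-B}$.*

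*Proof.* Let $0\le j\le r$, and let $m$ be in the support of $\alpha_{ij}*\dots*\alpha_{i1}*\beta_i$. By (11) and the divisor bound, $\tau(m)\ll L^2$. The convolution at $m$ has at most $\tau(m)^r$ terms, so its value is $O(L^{2r+n})$. This is at most $L^\nu$ for large $\ell$. The same holds with $\beta_i'$ in place of $\beta_i$.

Consequently the functions
$$\gamma_1=L^{-\nu}(\beta_i-\beta_i'),\qquad\gamma_{j+1}=\alpha_{ij}*\gamma_j\quad(1\le j\le r)$$
are all 1-bounded. Put $X_j=XA_1\cdots A_{j-1}$, so that $\gamma_j$ is supported in $[\pm X_j]$. We claim that
$$U_j(\gamma_j;X_j)\ll A_j^{-2C}\qquad(1\le j\le r+1).$$
For $j=1$ this follows from Lemma 5. If it holds for some $j\le r$, then Theorem C gives
$$U_{j+1}(\gamma_{j+1};X_{j+1})^C\ll A_j^{-1}+A_j^{-C}\ll A_{j+1}^{-2C^2},$$
which is the claim for $j+1$. The case $j=r+1$ proves the lemma. ∎

**Lemma 7.** *At least $A^r/L$ tuples $(a_{ij})\in\prod_{i,j}\mathcal A_{ij}$ have pairwise coprime entries.*

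*Proof.* Choose the $y_{ij}\in\mathcal Y_{ij}$ uniformly and independently, and put $a_{ij}=\mathrm{Nm}(y_{ij})$. No prime in $S$ divides $a_{ij}$. Let $Y\gg L^{1/n}$ be the least length of the progressions making up the sets $\mathcal Y_{ij}$. The norm form is monic of degree $n_i\le n$ in the first coordinate. So for $p\notin S$,
$$\Pr(p\mid a_{ij})\le n\Big(\frac1p+\frac1Y\Big).$$

Consider two different entries. They share a prime $p\le Y$ with probability at most
$$\sum_{p\notin S}\frac{4n^2}{p^2}\le\frac1{2r^4}.$$
The first entry has $O(1)$ prime factors larger than $Y$. Each of these divides the second entry with probability at most $2n/Y=o(1)$.

There are at most $r^4/2$ pairs of entries. So all entries are pairwise coprime with probability at least $3/4-o(1)$. This gives $\gg A^r$ tuples $(y_{ij})$. By (9), each tuple $(a_{ij})$ comes from at most $L^{o(1)}$ of them. ∎

### 5.4. Counting solutions

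Put
$$\mathcal D=\{u\in\mathbb Z^s:\ |u-Nu^{(\infty)}|\le\eta N,\ \ u\in u^{(p)}+M'\mathbb Z_p^s\text{ for all }p\in S\}.$$
By the Chinese remainder theorem, this is a product of progressions. By (8), for small $\eta$ every $u\in\mathcal D$ satisfies
$$|u|\le N,\qquad0<\sigma_if_i(u)\le2^{-r}N. \tag{12}$$
Define
$$\Sigma=\sum_{u\in\mathcal D}\prod_{i=1}^rF_i(f_i(u)),\qquad\Sigma'=\sum_{u\in\mathcal D}\prod_{i=1}^rF_i'(f_i(u)).$$
Replace $F_i$ by $F_i'$ one index at a time. Lemmas 2 and 6 give
$$|\Sigma-\Sigma'|\ll N^sL^{r\nu}L^{-B/2^{r+1}}=N^sL^{-3}. \tag{13}$$

We now bound $\Sigma'$ from below. Expand the convolutions. All terms are non-negative, so we may keep only the tuples $(a_{ij})$ from Lemma 7. Fix one of them and put $a_i=a_{i1}\cdots a_{ir}$. Then $2^{-r}A<a_i\le A\le z$. Suppose that $u\in\mathcal D$ satisfies
$$v_p(f_i(u))=v_p(a_i)\qquad\text{for all $i$ and all }p\le z\text{ with }p\notin S. \tag{14}$$
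Then $m_i=f_i(u)/a_i$ is an integer, and $0<\sigma_im_i\le X$ by (12).

We check that $m_i\in V_{i,p}$ for every $p\le z$. For $p\notin S$ this is (14). For $p\in S$ we have $f_i(u)\equiv\mathrm{Nm}(x_i^{(p)})$ modulo $M'$, so $f_i(u)\in V_{i,p}$. The set $V_{i,p}$ is a coset of the group $\mathrm{Nm}(1+M\mathcal O_{i,p})$, which contains $a_i$. So $m_i\in V_{i,p}$ here too. Thus $\beta_i'(m_i)=\kappa_i$, and each such $u$ contributes $\prod_i\kappa_i\ge\ell^{-O(1)}$.

To count these $u$, let $p\notin S$ and put $e_p=v_p(a_1\cdots a_r)$. The conditions (14) at $p$ define a subset of $\mathbb Z_p^s$ of measure at least
$$p^{-e_p}(1-r/p).$$
For $e_p=0$ this is a union bound. For $e_p>0$, the prime $p$ divides exactly one $a_i$. The set where $p^{e_p}\mid f_i(u)$ has measure $p^{-e_p}$. From it we remove the subsets where $p^{e_p+1}\mid f_i(u)$, or where $p\mid f_{i'}(u)$ for some $i'\ne i$. Each of these $r$ subsets has relative measure $1/p$, by the choice of $S$.

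Apply Lemma 4 with $d=s$, $T=N$ and $q=M'(a_1\cdots a_r)^2\le z$. By (7), its main term is at least $N^sA^{-r}\ell^{-O(1)}$. This dominates the error term, because $A$ is a fixed power of $L$. Summing over the tuples from Lemma 7, we get
$$\Sigma'\ge N^sL^{-1}\ell^{-O(1)}\ge N^sL^{-2}.$$
Together with (13), this shows that $\Sigma>0$ for large $\ell$.

### 5.5. The rational point

Since $\Sigma>0$, there is a $u\in\mathcal D$ such that, for each $i$,
$$0\ne f_i(u)=\mathrm{Nm}(x_i),\qquad x_i=y_{i1}\cdots y_{ir}\,x_i',$$
where $y_{ij}\in\mathcal Y_{ij}$ and $x_i'$ is one of the elements counted by $\beta_i$. The number $N$ is a power of $(M+1)^n$, so each $N^{1/n_i}$ is an integer congruent to $1$ modulo $M$. Hence
$$(\tilde u,\tilde x_i)=\big(u/N,\ x_i/N^{1/n_i}\big)\in\mathcal V(\mathbb Q).$$

For $p\in S$ we have $\tilde u\equiv u^{(p)}$ modulo $M$. Also $\tilde x_i\in x_i^{(p)}(1+M\mathcal O_{i,p})$, so $\tilde x_i\equiv x_i^{(p)}$ modulo $M$.

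At the real place, $|\tilde u-u^{(\infty)}|\le\eta$. The definition of $\Gamma_i$ gives $\tilde x_i=\rho_i\,x_i^{(\infty)}(1+O(\eta))$ for some real $\rho_i>0$. Taking norms,
$$f_i(\tilde u)=\rho_i^{n_i}f_i(u^{(\infty)})(1+O(\eta)).$$
It follows that $\rho_i=1+O(\eta)$, and so $\tilde x_i=x_i^{(\infty)}+O(\eta)$. This proves Theorem B. ∎

## 6. Deduction of Theorem A

This step follows [BM, §1.2]. Let $e_1,\dots,e_r$ be the distinct roots of $P$. We use the following case of a theorem of Schindler and Skorobogatov [SS, Theorem 2.1].

**Descent theorem.** *Suppose that for all $\lambda_1,\dots,\lambda_r\in\mathbb Q^\times$ the variety*
$$W_\lambda:\qquad t-e_i=\lambda_i\,\mathrm{Nm}_K(x_i)\ne0\qquad(1\le i\le r)$$
*satisfies the Hasse principle and weak approximation. Then the Brauer–Manin obstruction is the only obstruction to the Hasse principle and weak approximation on any smooth proper model of $\mathrm{Nm}_K(x)=P(t)$.*

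Theorem B applies to the variety
$$\mathcal V:\qquad u_2=\mathrm{Nm}_K(y_0)\ne0,\qquad\lambda_i^{-1}(u_1-e_iu_2)=\mathrm{Nm}_K(y_i)\ne0\quad(1\le i\le r),$$
since its $r+1$ linear forms are pairwise non-proportional. The formulas $t=u_1/u_2$ and $x_i=y_i/y_0$ define a morphism $\mathcal V\to W_\lambda$. It has the section $u_1=t$, $u_2=1$, $y_0=1$, $y_i=x_i$.

Given local points of $W_\lambda$ at all places, lift them by this section. Approximate the lifts by a rational point of $\mathcal V$, and map that point back to $W_\lambda$. This shows that $W_\lambda$ satisfies the Hasse principle and weak approximation. Theorem A follows from the descent theorem. ∎

## References

[BM] T. D. Browning and L. Matthiesen, *Norm forms for arbitrary number fields as products of linear polynomials*, Ann. Sci. Éc. Norm. Supér. 50 (2017); arXiv:1307.7641.

[BMS] T. D. Browning, L. Matthiesen and A. N. Skorobogatov, *Rational points on pencils of conics and quadrics with many degenerate fibres*, Ann. of Math. 180 (2014), 381–402.

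[CHS] J.-L. Colliot-Thélène, D. Harari and A. N. Skorobogatov, *Valeurs d'un polynôme à une variable représentées par une norme*, London Math. Soc. Lecture Note Ser. 303 (2003), 69–89.

[FH] N. Frantzikinakis and B. Host, *Higher order Fourier analysis of multiplicative functions and applications*, J. Amer. Math. Soc. 30 (2017), 67–157.

[G] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001), 465–588.

[GT1] B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010), 1753–1850.

[GT2] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012), 465–540.

[GTZ] B. Green, T. Tao and T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012), 1231–1372.

[GrT] L. Grimmelt and J. Teräväinen, *Random linear configurations in dense sets and primes*, arXiv:2607.28091.

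[HBS] D. R. Heath-Brown and A. N. Skorobogatov, *Rational solutions of certain equations involving norms*, Acta Math. 189 (2002), 161–177.

[HSW] Y. Harpaz, A. N. Skorobogatov and O. Wittenberg, *The Hardy–Littlewood conjecture and rational points*, Compos. Math. 150 (2014), 2095–2111.

[HW] Y. Harpaz and O. Wittenberg, *On the fibration method for zero-cycles and rational points*, Ann. of Math. 183 (2016), 229–295.

[K] W. Kai, *Linear patterns of prime elements in number fields*, arXiv:2306.16983.

[LSS] J. Leng, A. Sah and M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17995.

[M] L. Matthiesen, *On the square-free representation function of a norm form and nilsequences*, J. Inst. Math. Jussieu 17 (2018), 107–135.

[P] S. Peluse, *On the polynomial Szemerédi theorem in finite fields*, Duke Math. J. 168 (2019), 749–774.

[PP] S. Peluse and S. Prendiville, *Quantitative bounds in the nonlinear Roth theorem*, arXiv:1903.02592.

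[SS] D. Schindler and A. N. Skorobogatov, *Norms as products of linear polynomials*, J. London Math. Soc. 89 (2014), 559–580.

[TT] T. Tao and J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, arXiv:2107.02158.
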